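# Toric degenerations without local rigidity or polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gross–Siebert reconstruction theorem without a polarization. Local rigidity is replaced by a log canonicity condition and the requirement that no branch of the log singular locus crosses itself. In dimension three the only remaining hypothesis is that the log singular curves meet the toric curves transversally. We also show that self-crossing is a genuine obstruction: there is a locally rigid, positive, pre-polarized toric log Calabi–Yau fourfold pair that arises from no formal toric degeneration.

## 1. Introduction

Let $\Bbbk$ be algebraically closed of characteristic zero. Let $(X,D)$ be an $n$-dimensional positive toric log CY-pair with proper irreducible components (see §2.1). We assume neither that $X$ is pre-polarized nor that it has finitely many components.

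A closed toric stratum $X_\omega$ has open orbit $T_\omega$ and toric boundary $\partial X_\omega$. We reserve $\sigma$ for components and $\tau$ for codimension two strata. We reserve $\rho$ for *slabs*, the codimension one strata lying on two components. The log structure is defined on $U=X\setminus Z$, where $Z=\bigcup Z_\rho$ and each $Z_\rho\subset X_\rho$ is an effective Cartier divisor containing no stratum. We say that $X$ *arises from a formal toric degeneration* if it is, with its given log structure, the central fibre of one [GS, Def. 1.9].

### Known results

The main theorem of Gross and Siebert [GS, Thm. 1.30] asserts that $X$ arises from a formal toric degeneration if it is pre-polarized and *locally rigid*. Local rigidity means that, for every $\tau$:

- (i) the Newton polytopes of the divisors $Z_\rho\cap X_\tau$ have no lattice points except their vertices;
- (ii) these divisors are reduced and irreducible, and at most three of them coincide;
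- (iii) their Newton polytopes are Minkowski transverse.

The refinements in [GHS] and [RS] rely on this theorem for existence. Building on Chan–Leung–Ma [CLM], Felten–Filip–Ruddat [FFR, Thm. 1.7] smooth proper toroidal crossing spaces that have a transverse anticanonical divisor and elementary toric local models at all log singular points. Felten [Fe] proves unobstructedness for proper log toroidal Calabi–Yau spaces, given a compatible system of local deformations. Felten–Zach [FZ] go beyond toroidal log singularities for certain surfaces, and report finding no threefold examples. A different class of threefold log singularities is the subject of conjectures in [CGR].

### New results

Let $p\in Z$ be a scheme-theoretic point. Call two slabs $\rho,\rho'$ with $p\in Z_\rho\cap Z_{\rho'}$ *linked at $p$* if they contain a common $X_\tau$ on which $Z_\rho\cap X_\tau$ and $Z_{\rho'}\cap X_\tau$ share a component through $p$. A *branch at $p$* is a class of the equivalence relation generated by linking. Our hypotheses are the following.

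**(LC)** For all $\tau\subset\rho$, the pair $(X_\tau,\ \partial X_\tau+Z_\rho\cap X_\tau)$ is log canonical.

**(NC)** Let $p\in Z$ have codimension at most $4$ in $X$. If two slabs $\rho,\rho'$ of one branch at $p$ contain a common $X_\tau\ni p$, then $Z_\rho\cap X_\tau=Z_{\rho'}\cap X_\tau$ near $p$.

**Theorem A.** *A positive toric log CY-pair with proper irreducible components that satisfies (LC) and (NC) arises from a formal toric degeneration of CY-pairs.*

**Proposition B.**

1. *For $n\le2$ both hypotheses are vacuous. For $n=3$ they hold if and only if every $Z_\rho\cap X_\tau$ is reduced.*
2. *Conditions (i) and (ii) imply (LC). They also imply (NC), unless two distinct divisors $Z_\rho\cap X_\tau$ have a common component on a toric divisor of $X_\tau$. This cannot happen if their Newton polytopes have no parallel edges, as in the simple case of [GS, Rem. 1.29].*

Thus Theorem A dispenses with the polarization, condition (iii), irreducibility and the bound of three, and it weakens (i) to (LC). Unlike [FFR] and [Fe], it needs neither properness of $X$ nor toroidal log singularities. For example, when $n=3$ the curves $Z_\rho$ may have arbitrary singularities inside $T_\rho$, and any number of them may meet at a point of $X_\tau$.

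The only locally rigid pairs not covered are those violating (NC), which requires $n\ge4$. For these the conclusion can be false.

**Theorem C.** *There is a proper, locally rigid, positive, pre-polarized toric log CY-pair of dimension four that does not arise from a formal toric degeneration.*

So (NC) cannot be dropped, and [GS, Thm. 1.30] needs an additional hypothesis in dimension four. The simple case [GS, Thm. 0.1] is unaffected.

Our proof does not produce the canonical wall structure of [GS], and we do not treat the non-toric components allowed in [FFR]. We take thickened components and complete intersection models from [GS, §§2.1, 4.4]. The principle that obstructions die in de Rham cohomology underlies the Bogomolov–Tian–Todorov theorem and [CLM]. The relation between normalizing slab functions and periods is due to [GS] and [RS]. The main new step is to normalize the periods of each slab using Deligne's splitting of a mixed Hodge structure.

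## 2. Preliminaries

The case $n=1$ is log smooth and unobstructed, so let $n\ge2$.

### 2.1. The central fibre

We use only the following properties from [GS, §1.2] and [GS06, Thm. 3.22]. They involve no polarization, and we take them as the definition of our setting.

The scheme $X$ is a separated, locally finite union of proper toric varieties. The union $V(\omega)$ of the orbits whose closure contains $X_\omega$ is $X_\Sigma\times T_\omega$, where $X_\Sigma=\operatorname{Spec}\Bbbk[\Sigma]$. Here $\Sigma$ is a fan with convex support in the lattice $\bar M_\omega$ of normal characters, and $D$ corresponds to $\partial|\Sigma|$. Both $X$ and $D$ are Cohen–Macaulay. The fan carries a strictly convex integral piecewise linear function $\varphi$. Put
$$P=\{(m,a): m\in|\Sigma|,\ a\ge\varphi(m)\},\qquad t=z^{(0,1)} .$$
The log scheme $U$ is Zariski locally strict étale over the special fibre of $\operatorname{Spec}\Bbbk[P]\times T_\omega$.

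Characters of $X_\sigma$ lift canonically to sections $z_\sigma^m$ of $\mathcal M^{\rm gp}$ on $X_\sigma\cap U$. Orient each slab from one component $\sigma$ to the other, $\sigma'$, and let $d_\rho$ be its primitive normal, positive on $\sigma'$. Then
$$z_{\sigma'}^m=z_\sigma^m\,(t^{l_\rho}f_\rho)^{\langle d_\rho,m\rangle}\quad\text{on }X_\rho\cap U. \tag{1}$$
Here $l_\rho$ is the kink of $\varphi$, and the *slab function* $f_\rho$ is a local equation of $Z_\rho$. The slab functions determine the log structure up to unique isomorphism. Around an interior $\tau$ (one not contained in $D$), with cyclic orientations, they satisfy
$$\prod_{\rho\supset\tau} d_\rho\otimes f_\rho|_{X_\tau}=1. \tag{2}$$
Factors that are units and satisfy (2) can be removed locally by a substitution $z^m\mapsto h_mz^m$, where the units $h_m$ are piecewise multiplicative in $m\in\bar M_\omega$. Such a substitution is étale along $T_\omega$.

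The sequence
$$0\to\mathcal O_X\to\bigoplus_\sigma\mathcal O_{X_\sigma}\xrightarrow{\delta}\bigoplus_\rho\mathcal O_{X_\rho}\xrightarrow{\delta}\bigoplus_{\tau\text{ interior}}\mathcal O_{X_\tau} \tag{3}$$
is exact. Indeed, in weight $m$ it computes $H^0$ and $H^1$ of the interior of the star of $m$, which is contractible.

Let $\Theta$ be the relative log tangent bundle of $U$. Its restriction to $X_\sigma\cap U$ extends to the trivial bundle $\Theta_\sigma=T_{X_\sigma}(-\log\partial X_\sigma)$. Let $\partial_\rho$ be the invariant field given by $d_\rho$, and put
$$Q_\rho=\Theta_\sigma|_{X_\rho}+\mathcal O(Z_\rho)\,\partial_\rho\ \cong\ \mathcal O^{n-1}\oplus\mathcal O(Z_\rho).$$
By (1), using $\sigma'$ gives the same sheaf of rational sections of $\Theta|_{X_\rho}$. Since $Z_\rho$ contains no orbit, its torus translates have no common point. So $\mathcal O(Z_\rho)$ is globally generated, and $H^1(Q_\rho)=0$ by Demazure vanishing.

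Write $\mathrm{vol}_\omega$ for the standard invariant volume form on $T_\omega$. By (1) and (3), the forms $\mathrm{vol}_\sigma$ glue to a log volume form $\Omega_0$ on $U$ with values in an orientation local system. That local system is constant on each closed stratum and on each $V(\omega)$, and we suppress it.

We record two consequences of the hypotheses.

- By (LC), each $Z_\rho\cap X_\tau$ is reduced. If $n\ge3$, every component of $Z_\rho$ meets some $T_\tau$, so $Z_\rho$ is generically smooth.
- Let $\mathcal E_\tau$ be the set of connected components of the divisors $Z_\rho\cap X_\tau$. Each $E\in\mathcal E_\tau$ is Cohen–Macaulay, hence connected in codimension one. By (NC), distinct members of $\mathcal E_\tau$ therefore have no common irreducible component.

### 2.2. Logarithmic forms

We may assume $X$ connected. It is then defined over a countable algebraically closed field, so we may assume $\Bbbk\subset\mathbb C$.

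For a smooth variety $S$ of dimension $d$, let $L(S)$ be the space of $d$-forms with logarithmic poles on a normal crossing compactification. By [De], $L(S)$ injects into de Rham cohomology, with image $F^dH^d(S)$.

**Lemma 1.** *There are decompositions $H^d(S)=L(S)\oplus C(S)$ compatible with restriction to dense open subsets and with residues along smooth divisors.*

*Proof.* Over $\mathbb C$, take $C(S)=\bigoplus_{p<d}I^{p,q}$ in Deligne's functorial splitting [De, 1.2.11]. Over $\Bbbk$, compose the resulting projection $H^d(S)\to L(S)\otimes\mathbb C$ with one fixed $\Bbbk$-linear retraction $\mathbb C\to\Bbbk$, and take the kernel. ∎

Put $S_\omega=T_\omega\setminus Z$. Since $\mathrm{vol}_\tau$ trivializes $K_{X_\tau}+\partial X_\tau$, hypothesis (LC) gives
$$H^0(X_\tau,\mathcal O(E))\cdot\mathrm{vol}_\tau\subset L(S_\tau)\qquad(E\in\mathcal E_\tau). \tag{4}$$

### 2.3. Gluing data

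Let $A_k=\Bbbk[t]/(t^{k+1})$ with $k\ge1$, and let $U_{k-1}$ be a log smooth deformation of $U$ over $A_{k-1}$. Log smooth lifts to $A_k$ exist on affine open sets and are unique there up to isomorphism. Their automorphisms are the maps $\exp(t^kq)$ with $q\in\Theta$ [Ka, Prop. 3.14].

Let $J_\sigma$ be the ideal generated by the sections of the log structure that have order $>k$ along $X_\sigma$. Put $J_\omega=\sum_{\sigma\supset\omega}J_\sigma$. An *$\omega$-piece* is a lift of $V(J_\omega)\subset U_{k-1}$ that is locally isomorphic to the subscheme $V(J_\omega)$ of a log smooth lift. It is supported on $X_\omega\cap U$. Its ideal $(t^k)$ is $\mathcal O_{X_\omega}$, so its sheaf of automorphisms is $\Theta|_{X_\omega}$.

A *gluing datum* consists of $\sigma$-pieces $\mathcal U_\sigma$ and isomorphisms $\gamma_\rho$ between the two induced $\rho$-pieces. Composing the $\gamma_\rho$ around an interior $\tau$ gives the *holonomy* $\exp(t^ko_\tau)$, with $o_\tau\in\Gamma(X_\tau\cap U,\Theta)$.

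*Twisting* a datum by $q=(q_\rho)$ means composing each $\gamma_\rho$ with $\exp(t^kq_\rho)$. This adds $\delta q$ to $o$. Twisting by a coboundary $\delta\xi$ gives an isomorphic datum.

**Lemma 2.** *Over any open subset of $U$, log smooth lifts of $U_{k-1}$ are equivalent to gluing data with trivial holonomy.*

*Proof.* Both form stacks. By exactness of (3) tensored with $\Theta$, the restriction functor is fully faithful and locally essentially surjective. ∎

### 2.4. Cohomology of pieces

Let $\mathcal U$ be locally strict étale over $\operatorname{Spec}(\Bbbk[P]/J_\omega)$ times a torus, for example an $\omega$-piece. Let $K$ be its log de Rham complex over $A_k$, let $K_0$ be the restriction of $K$ to $\mathcal U_{\rm red}$, and let $\tilde K$ be the absolute log de Rham complex over $\Bbbk$. Write $H^*$ and $H_0^*$ for the hypercohomology of $K$ and $K_0$. The Gauss–Manin operator $\nabla$ on $H^*$ is the connecting map of
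$$0\to K[-1]\xrightarrow{d\log t\,\wedge}\tilde K\to K\to0 .$$

**Lemma 3.**

(a) *Restriction to the open orbit induces isomorphisms on $H^*$ and on $H^*_0$.*

(b) *Over an affine open $S\subset S_\omega$, an $\omega$-piece is isomorphic to $S\times\operatorname{Spec}\Bbbk[P]/J_\omega$, with $P$ the monoid of $\omega$. In any such trivialization,*
$$H^*=H_0^*\otimes A_k,\qquad H_0^*=H^*(S)\otimes\textstyle\bigwedge^*\bar M_\omega,\qquad\nabla=t\partial_t .$$

*Proof.* (a) The inclusion of the open orbit is affine. Locally it is given by localizing $\Bbbk[P]/J_\omega$ at the face $F_\omega$ of $\omega$. Let $\mathbf 1$ be the exponent of $t$. The kernel and cokernel of the localization are graded modules with no weight in $\mathbb Z\mathbf 1+F_\omega$. They are unions of graded submodules having finite filtrations with quotients $\Bbbk[F]z^\mu$, for faces $F\subset F_\omega$.

For such a quotient we have $\mu\notin\mathbb Z\mathbf 1+F^{\rm gp}$, since otherwise $\mu+F$ would meet $\mathbb Z\mathbf 1+F$. This subgroup is saturated, so some linear form $\nu$ vanishes on it and not on $\mu$. The Lie derivative along the invariant field $\partial_\nu$ acts on the corresponding subquotient of the de Rham complex as the nonzero scalar $\nu(\mu)$, also after étale pullback. It is null-homotopic by Cartan's formula, so the subquotient is acyclic. The same proof applies to $K_0$.

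(b) Lifting the normal characters gives the trivialization. By Cartan's formula, only monomials of normal weight zero contribute to cohomology, and these are the powers of $t$. ∎

In all our applications the open orbit of $\mathcal U$ is affine. Projection to the $k$-eigenspace $t^kH_0^*$ of $\nabla$ then defines a map
$$\mathrm{pr}:H^*\to H_0^* .$$
It commutes with restriction to open subsets and to smaller pieces, because $\nabla$ does. In a trivialization as in (b), it takes the coefficient of $t^k$.

## 3. Local models

### 3.1. Charts

Call a point $p\in Z$ *special* if it lies on some $X_\tau$ and has codimension at most $4$ in $X$. It then lies in an orbit $T_\omega$ of codimension two or three.

**Lemma 4.** *Let $R$ be a branch at a special point $p$.*

(a) *Some $w\in\mathcal O_{X,p}$ restricts to an equation of $Z_\rho$ for every $\rho\in R$.*

(b) *Suppose functions $g_\rho$ on $X_\rho$, for $\rho\in R$, agree modulo $w$ on all common $X_\tau$. Then some $G\in\mathcal O_{X,p}$ satisfies $G\equiv g_\rho \bmod w$ on each $X_\rho$.*

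*Proof.* Let $\beta$ be a stratum through $p$ contained in a slab $\rho\in R$. The ideal $(f_\rho)$ on $X_\beta$, and the class of $g_\rho$ modulo it, do not depend on $\rho$. In codimension two this is (NC) and the assumption. In codimension three it follows because $R$ is connected by links.

Choose compatible functions $w_\beta$ and $G_\beta$ by induction on $\dim X_\beta$. On the faces $\beta'$ of $\beta$, the units $w_{\beta'}/f_\rho$ are compatible, and so are the functions $(G_{\beta'}-g_\rho)/w_{\beta'}$. Compatible functions on a union of toric strata extend. Extend these to $u$ and $a$ on $X_\beta$, and put $w_\beta=uf_\rho$ and $G_\beta=g_\rho+w_\beta a$. Finally extend to $X$. ∎

Let $w_1,\dots,w_s$ be these functions for the branches $R_1,\dots,R_s$ at $p$. Taking orders of vanishing in (2) gives $\sum_{\rho\in R_i,\,\rho\supset\tau}d_\rho=0$ for each interior $\tau$. So there is a convex integral piecewise linear function $\psi_i$ on $\Sigma$ with kink $1$ along the slabs of $R_i$ and kink $0$ elsewhere.

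Remove the remaining unit factors as in §2.1. We obtain a *chart at $p$*: an affine neighbourhood $V$ with an étale map $V\to X_\Sigma\times T_\omega$, in whose coordinates the slab functions are $w_i$ for $\rho\in R_i$ and $1$ for all other $\rho$. We also regard each $V(\rho)$ as a chart, with $s=1$ and $w_1=f_\rho$.

### 3.2. Models

Given a chart, put
$$\tilde P=\{(m,a,b): (m,a)\in P,\ b_i\ge\psi_i(m)\}.$$
Let $e_i$ be the monomial of the $i$-th unit vector in $b$. The special fibre of $\operatorname{Spec}\Bbbk[\tilde P]\times T_\omega$ is $X_\Sigma\times\mathbb A^s\times T_\omega$. Let $\mathcal A$ be the formal scheme, étale over the $t$-adic completion, with special fibre $V\times\mathbb A^s$. For lifts $F_i\in\mathcal O(\mathcal A)$ of the $w_i$, define the *model*
$$\mathcal V(F)=\{e_i=F_i\text{ for all }i\}\subset\mathcal A .$$
It is flat over $\Bbbk[[t]]$ with special fibre $V$. On $V(\rho)$ we require $F\in\mathcal O(T_\rho)[t]$, so the model is $xy=t^lF$.

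The *$\sigma$-coordinates* are given by $(m,a)\mapsto(m,a,\psi_\sigma(m))$, where $\psi_\sigma$ is the linear extension of $\psi|_\sigma$. Near a point of $X_\sigma\setminus Z$, for each $i$, either $w_i$ is a unit or $\psi_i$ is linear on the star of the stratum. There these coordinates define an étale map to $\operatorname{Spec}\Bbbk[P]\times T_\omega$, and different choices of $\sigma$ differ by units. The resulting log structure has the slab functions of the chart. Hence $\mathcal V(F)\setminus Z$ is a log smooth deformation of $V\cap U$. It has three further properties.

**(M1)** Let $\mathcal S_\sigma$ be the étale lift of $V\cap X_\sigma$ over $\operatorname{Spec}(\Bbbk[P]/J_\sigma)\times T_\omega$. The $\sigma$-coordinates identify the $\sigma$-piece with $\mathcal S_\sigma\setminus Z$. Functions and log forms on it extend to $\mathcal S_\sigma$, which has depth at least two along $Z$ [GS, Lemma 2.35].

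**(M2)** Log volume forms on $\mathcal V(F)\setminus Z$ lift from $A_{k-1}$ to $A_k$. Indeed, the form $\mathrm{vol}_\sigma\wedge de_1\wedge\dots\wedge de_s$ is independent of $\sigma$, so its residue trivializes the top log forms. Functions extend across $Z$ because $V$ is Cohen–Macaulay, and then they lift.

**(M3)** Replacing $F_i$ by $F_i+t^kG_i$ twists the gluing datum by $q_\rho=\pm(G_i/w_i)\partial_\rho$ for $\rho\in R_i$. Indeed, the gluing map is $z_{\sigma'}^m=z_\sigma^m(t^{l_\rho}e_i)^{\langle d_\rho,m\rangle}$, and the function $e_i$ on $\mathcal S_\sigma$ changes by $t^kG_i$.

If $U_{k-1}|_V$ is identified with a truncated model, we call the same model truncated over $A_k$ a *model lift*.

From now on $W$ denotes an irreducible component of some $Z\cap X_\tau$. Near a general point of $W$, or of $Z_\rho$ if $n\ge3$, only one $e_i$ matters and it can be used as a coordinate. The model is then étale over a *standard model* $\operatorname{Spec}\Bbbk[\tilde P]\times\mathbb A^r$. Here $s=1$, and $\Sigma$ is the fan of the stratum through the point.

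The next lemma is a special case of the base change theorem of [FFR].

**Lemma 5.** *On an affine étale open of a standard model, relative log vector fields defined off $Z$ lift from $A_j$ to $A_k$ for $j\le k$.*

*Proof.* By successive approximation we may assume $j=0$. By flat base change we may work on $\operatorname{Spec}\Bbbk[\tilde P]$ itself and take the field to be homogeneous.

Such a field equals $z^\mu\partial_\nu$, with $\mu=(m,\varphi(m),b)$, on the components $\sigma\ni m$, and it vanishes on the others. Agreement on slabs makes $\nu$ independent of $\sigma$. If $b\ge\psi(m)$, the same formula gives a lift.

Otherwise, regularity on $X_\sigma$ forces $b=\psi(m)-1$ and forces $\nu$ to be proportional to the linear form $b-\psi_\sigma$, for every $\sigma\ni m$. These $\psi_\sigma$ therefore coincide, and every other linear piece of $\psi$ takes a value $<\psi(m)$ at $m$. So the only pole of $z^\mu$ is a simple pole along the toric divisor of $\nu$. That divisor is not in the log boundary, and $z^\mu\partial_\nu$ is regular along it. So the formula again gives a lift. ∎

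**Lemma 6.** *Let $n\ge3$. Any two model lifts of $U_{k-1}$ are, locally on $X$, twists of each other by a section of $\bigoplus Q_\rho$.*

*Proof.* First work near a general point of $Z_\rho$. In either model the two normal coordinates have lifts with $xy=t^lh$ and $h\equiv f_\rho+ax+by\bmod t$. Replacing $(x,y)$ by $(x-t^lb,\,y-t^la)$ makes $h\equiv f_\rho\bmod t$. Along $T_\rho\setminus Z$ this only multiplies $x$ and $y$ by units.

Complete $f_\rho$ to étale coordinates on $T_\rho$. Both models are then the étale lift of the same map to $\{xy=t^le\}\times\mathbb A^{n-2}$. So they are isomorphic as log deformations of $U$. Automorphisms over $A_{k-1}$ are exponentials of vector fields, and they lift by Lemma 5. Hence the two models are isomorphic as lifts of $U_{k-1}$.

In general, the two $\sigma$-pieces are thus locally isomorphic outside a subset of codimension at least three in $X_\sigma$. Their isomorphisms form a torsor under $\Theta_\sigma$ there. Over an affine open this torsor is trivial, because $X_\sigma$ is Cohen–Macaulay. After identifying the pieces, the gluing maps differ by rational sections that lie in $Q_\rho$ in codimension one, hence everywhere. ∎

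### 3.3. Displacements

Fix $W\subset X_\tau$, with generic equation $w$. Along $W$, a field $\xi\in\Theta_\sigma|_{X_\tau}$ is *tangent* if $\xi(w)\in(w)$. By (1), the module $\Theta_W$ of tangent fields does not depend on $\sigma$.

Let $q\in\bigoplus Q_\rho$ satisfy $\delta q=0$ near the generic point of $W$. Choose $\xi_\sigma\in\Theta_\sigma$ such that $(q-\delta\xi)_\rho(w)\in(w)$ on $X_\tau$ for all $\rho\supset\tau$. For the slabs with $W\subset Z_\rho$ we then have
$$(q-\delta\xi)_\rho\equiv c_\rho\,\partial_\rho\bmod\Theta_W,\qquad c_\rho\in w^{-1}\mathcal O/\mathcal O .$$
The functions $\xi_\sigma(w)|_W$ are unique up to a common summand. By (1), changing that summand shifts all the $c_\rho$ equally. So the *displacements* $c_\rho-c_{\rho'}$ of $q$ are well defined. They are linear in $q$, vanish on coboundaries, and depend only on $q|_{X_\tau}$.

**Lemma 7.** *Take a model lift in a chart at a special point $p$, and let $q\in\bigoplus Q_\rho$ satisfy $\delta q=0$ near $p$.*

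(a) *For $p\in E\in\mathcal E_\tau$, the displacements of $q$ along $E$ are regular sections of $\mathcal O_E(E)$ near $p$.*

(b) *If all displacements vanish, then the twist by $q$ is a model lift near $p$.*

*Proof.* We use vector fields of $\mathcal A$ along $V$. Let $N$ be the space of invariant fields killing $t$ and all $e_j$. Let $Y_{\sigma,j}=\partial/\partial e_j$ in $\sigma$-coordinates. Across a slab,
$$Y_{\sigma',j}-Y_{\sigma,j}=-w_j^{-1}\partial_\rho\ \text{ if }\rho\in R_j,\qquad Y_{\sigma',j}=Y_{\sigma,j}\ \text{ otherwise}.$$
The functions $q_\rho(e_j)=q_\rho(w_j)$ are regular, so by (3) they equal $a_{\sigma',j}-a_{\sigma,j}$ for some regular $a_{\sigma,j}$. Then
$$q_\rho-\delta\Big(\sum_ja_{\sigma,j}Y_{\sigma,j}\Big)_\rho\equiv(g_\rho/w_i)\,\partial_\rho \pmod{N\otimes\mathcal O}\qquad(\rho\in R_i),$$
with $g_\rho$ regular. For the other slabs the left side lies in $N\otimes\mathcal O$.

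Along a component $W\ni p$ belonging to $R_i$, compute displacements using $\xi_\sigma$ with $\xi_\sigma(w_i)=a_{\sigma,i}$. The field $\xi_\sigma-\sum_j a_{\sigma,j}Y_{\sigma,j}$ is regular and kills $e_i$. It therefore has no pole along $W$ in the coordinates of any component. So the displacements are $(g_\rho-g_{\rho'})/w_i$, which proves (a).

If they vanish, Lemma 4(b) gives functions $G_i$ with $G_i\equiv g_\rho\bmod w_i$. Adding $\delta(\sum G_iY_{\sigma,i})$ leaves a cocycle in $N\otimes\mathcal O$, which is a coboundary by (3). Thus $q=\delta\tilde\xi$ for regular ambient fields $\tilde\xi_\sigma$.

Since $q$ is tangent to $V$, the functions $\tilde\xi_\sigma(e_j-w_j)$ glue to a function $G'_j$ on $V$. The fields $\xi_\sigma=\tilde\xi_\sigma-\sum_j G'_jY_{\sigma,j}$ lie in $\Theta_\sigma$. We get $(q-\delta\xi)_\rho=-(G'_i/w_i)\partial_\rho$ for $\rho\in R_i$, and zero for the other slabs. Now apply (M3). ∎

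A standard model at $W$ has an invariant absolute field $\xi$ with $\xi(t)=t$ that kills $e$ and the coordinates of $\mathbb A^{n-3}$. Call it an *Euler field*. It kills $\mathcal O_{X_\tau}$ and commutes with the invariant frame of $\Theta$. Therefore
$$[\xi,t^kq]=k\,t^kq\quad\text{on the $\tau$-piece.} \tag{5}$$

**Lemma 8.** *The twist relating two model lifts has zero displacements.*

*Proof.* Near a general point of $W$, let $\xi$ and $\xi'$ be Euler fields of the two lifts. By Lemma 5 we can add a relative field to $\xi$ so that it agrees with $\xi'$ on $U_{k-1}$. On the identified $\sigma$-pieces we then have $\xi'-\xi=t^k\zeta_\sigma$, with $\zeta_\sigma\in\Theta_\sigma$.

Each field respects its own gluing maps, so $t^k\delta\zeta=\pm[\xi',t^kq]$. By (5), $kq=\pm\delta\zeta$ on $X_\tau$. ∎

## 4. Proof of Theorem A

Fix a chart at every special point. We construct compatible log smooth deformations $U_k$ of $U$ over $A_k$, with log volume forms $\Omega_k$, such that:

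- **(I)** $U_k$ is a truncated model on each $V(\rho)$ and near each special point;
- **(II)** $\nabla[\Omega_k]=0$ over each $T_\sigma$.

Both hold for $k=0$. Assume them for $k-1$. Let $X'$ be the union of $U$ and the open sets in (I), and put $X'_\omega=X_\omega\cap X'$. The complement of $X'$ has codimension at least five in $X$. Since toric varieties are Cohen–Macaulay,
$$H^1(X'_\sigma,\mathcal O)=H^2(X'_\sigma,\mathcal O)=0,\qquad H^1(X'_\rho,Q_\rho)=0. \tag{6}$$

### Step 1. A gluing datum

Consider the $\sigma$-pieces that, near each point of $Z\cap X'_\sigma$, come from a model lift. By Lemma 6 they form a gerbe on $X'_\sigma$ banded by $\Theta_\sigma$. (For $n=2$, each point of $Z$ lies in just one chart, and the lemma is not needed.) By (6), there is a global object $\mathcal U_\sigma$.

Similarly, the isomorphisms $\gamma_\rho$ that differ locally from those of a model lift by a section of $Q_\rho$ form a $Q_\rho$-torsor on $X'_\rho$. It is trivial by (6).

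We obtain a gluing datum that, near each point of $Z\cap X'$, is the twist of a model lift by a section of $\bigoplus Q_\rho$. Such a description holds on the whole affine set $V(\rho)$. By the definition of $Q_\rho$ and (M3), the datum on $V(\rho)$ is therefore itself a model $xy=t^lF$.

### Step 2. Volume forms

By (M2) and (6), $\Omega_{k-1}$ extends to a volume form $\Omega_\sigma$ on $\mathcal U_\sigma$, uniquely up to $\Bbbk\,t^k\Omega_0$. By Lemma 3, $H^n(\mathcal U_\sigma)=A_k$. So by (II) we can normalize $\Omega_\sigma$ so that $\nabla[\Omega_\sigma]=0$.

On a $\rho$-piece, write $\Omega_{\sigma'}-\Omega_\sigma=t^kh\,\Omega_0$. The function $h$ is regular on $X_\rho\cap U$. Comparison with a volume form on the model over $V(\rho)$ shows that it is also regular on $T_\rho$. Thus $h$ is regular in codimension one, and hence constant. Both classes are killed by $\nabla$, so applying $\mathrm{pr}$ gives $h[\Omega_0]=0$. Since $[\mathrm{vol}_\rho]\ne0$ in $H^{n-1}(S_\rho)$, we get $h=0$.

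### Step 3. Periods

Use Čech–de Rham complexes for an affine cover of $U$. Since $\nabla[\Omega_\sigma]=0$, the form $\Omega_\sigma$ lifts to a cocycle $\tilde\Omega_\sigma$ of $\tilde K$. On the $\rho$-piece,
$$\tilde\Omega_{\sigma'}-\tilde\Omega_\sigma=d\log t\wedge\Pi_\rho$$
for a cocycle $\Pi_\rho$ of $K$. Define the *period*
$$\pi_\rho=\tfrac1k\,\mathrm{pr}[\Pi_\rho]\ \in\ H_0^{n-1}(X_\rho\cap U)=H^{n-1}(S_\rho)\oplus H^{n-2}(S_\rho)\wedge d\log x,$$
where $x$ is a normal character of $X_\sigma$.

Suppose that an automorphism $\exp(t^kq)$ of a $\rho$-piece or $\tau$-piece preserves the volume form. This means that $\iota_q\Omega_0$ is closed. By Cartan's formula, the automorphism changes $\tilde\Omega_\sigma$ by the total differential of $t^k\iota_q\tilde\Omega_\sigma$. On the reduced scheme, $\tilde\Omega_\sigma$ equals $\mathrm{vol}_\sigma$ plus a multiple of $d\log t$. So the change is
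$$d\log t\wedge\big(k\,t^k\iota_q\Omega_0+\text{a coboundary}\big).$$
This has two consequences. Twisting by such a $q_\rho$ changes $\pi_\rho$ by $\pm[\iota_{q_\rho}\Omega_0]$. Also, summing around an interior $\tau$, where the holonomy preserves the volume form by Step 2, gives
$$\sum_{\rho\supset\tau}\pm\,\pi_\rho|_{S_\tau}=[\iota_{o_\tau}\Omega_0]. \tag{7}$$

We also need the following observation.

**(R)** *Over an affine chart $V$, the periods can be computed with each $\tilde\Omega_\sigma$ replaced by a closed absolute form that is regular on $\mathcal S_\sigma$.*

Indeed, $\Omega_\sigma$ extends to $\mathcal S_\sigma$ by (M1), and $H^*(\mathcal S_\sigma)=H^*(\mathcal S_\sigma\setminus Z)$ by Lemma 3(a). So $\Omega_\sigma$ has a closed regular absolute lift. This lift differs from $\tilde\Omega_\sigma$ by $d\log t$ times a cocycle, and that cocycle is cohomologous to a closed regular form.

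### Step 4. Normalization

The component of $\pi_\rho$ in $H^{n-2}(S_\rho)$ is obtained by contracting with $\partial_\rho$ and taking the coefficient of $t^k$. Compute it using (R) on the model $xy=t^lF$.

The gluing map is equivariant for the torus generated by $\partial_\rho$, and it is the identity on $\mathcal O(T_\rho)[t]$. The weight zero parts of $\iota_{\partial_\rho}\tilde\Omega_\sigma$ and $\iota_{\partial_\rho}\tilde\Omega_{\sigma'}$ are regular forms on $T_\rho\times\operatorname{Spec}A_k$. So this component comes from $H^{n-2}(T_\rho)$ and is represented by an invariant form. We remove it by twisting with an invariant field in $\Theta_\sigma|_{X_\rho}$.

Every element of $L(S_\rho)$ has at most simple poles along $Z_\rho$ and $\partial X_\rho$. It therefore equals $\iota_{g\partial_\rho}\Omega_0$ for some $g\in H^0(\mathcal O(Z_\rho))$. A further twist by a section of $Q_\rho$ achieves
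$$\pi_\rho\in C(S_\rho)\quad\text{for every slab }\rho .$$
These twists preserve the conclusions of Steps 1 and 2.

For any $\tau\subset\rho$ there is an exact sequence
$$0\to H^{n-2}(S_\tau)\otimes\bar M_\tau\to H_0^{n-1}(S_\tau)\to H^{n-3}(S_\tau)\otimes\textstyle\bigwedge^2\bar M_\tau\to0 .$$
Here we used $H^{n-1}(S_\tau)=0$, which holds because $S_\tau$ is affine of dimension $n-2$. A class $\alpha\in H^{n-1}(S_\rho)$ restricts to $\operatorname{Res}(\alpha)\wedge d\log y$, where $y$ is the character defining $X_\tau$ in $X_\rho$. Lemma 1 therefore gives
$$\pi_\rho|_{S_\tau}\in C(S_\tau)\otimes\bar M_\tau . \tag{8}$$

### Step 5. The holonomy vanishes

Locally on $X'_\tau$ we have $o_\tau=\delta q$ with $q\in\bigoplus Q_\rho$. The log vector field $v$ that $o_\tau$ induces on $X_\tau$ is thus regular in codimension one, hence invariant. By (7) and (8), the form $\iota_v\mathrm{vol}_\tau$ is exact on $S_\tau$. Nonzero logarithmic forms are not exact [De], so $v=0$.

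Hence $o_\tau$ is normal to $X_\tau$ and has two scalar components. By (1), they lie locally on $X'_\tau$ in $\mathcal O+\sum_{E\in\mathcal E_\tau}\mathcal O(E)$. Distinct $E$ share no component, so the polar parts are sections of the sheaves $\mathcal O_E(E)$ on $E\cap X'$.

These sections extend to $E$, since $E$ is Cohen–Macaulay and $E\setminus X'$ has codimension at least two in $E$. They lift to $H^0(\mathcal O(E))$, since $H^1(X_\tau,\mathcal O)=0$. By (4),
$$\iota_{o_\tau}\Omega_0\in L(S_\tau)\otimes\bar M_\tau .$$
By (7) and (8), the class of this form lies in $C(S_\tau)\otimes\bar M_\tau$. Therefore $o_\tau=0$.

Lemma 2 now gives $U_k$. By (3), the forms $\Omega_\sigma$ glue to a form $\Omega_k$ satisfying (II). Property (I) holds on every $V(\rho)$.

### Step 6. Property (I) at special points

Near a special point, $U_k$ is the twist of a model lift by some $q$ with $\delta q=0$. By Lemma 7(b), it suffices to show that the displacements of $q$ vanish.

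By Lemma 8, the displacements do not depend on the chart. By Lemma 7(a), a displacement $c$ along $E\in\mathcal E_\tau$ is regular in codimension one on $E$. So it is a global section of $\mathcal O_E(E)$, and it lifts to $H^0(\mathcal O(E))$. By (4), for each component $W$ of $E$ and a small dense open $W^\circ\subset W$,
$$\operatorname{Res}_W(c\,\mathrm{vol}_\tau)\in L(W^\circ).$$
We show that the class of this residue also lies in $C(W^\circ)$, which forces $c=0$.

Work on a small affine $V$ around a general point of $W$, with the model lift in standard form and with Euler field $\xi$. Put $S=V\cap S_\tau$. By (R), we may write
$$\tilde\Omega_\sigma=\iota_\xi(d\log t\wedge\Omega_\sigma)+d\log t\wedge\eta_\sigma,$$
with $\eta_\sigma$ regular on $\mathcal S_\sigma$. Closedness gives $d\eta_\sigma=\pm\mathcal L_\xi\Omega_\sigma$, and this form vanishes on the reduced stratum $X_\tau$.

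The true gluing map is the model gluing map composed with $\exp(t^kq_\rho)$. On the $\tau$-piece, the second factor changes $\xi$ by $\pm kt^kq_\rho$, by (5). It changes $\eta_{\sigma'}$ by the exact form $\pm t^kd\iota_{q_\rho}\eta_{\sigma'}$.

The model gluing maps preserve normal weights and fix $\mathcal O(S)[t]$. They therefore commute with taking the coefficient of $t^k$. Write that coefficient of $\eta_\sigma$ as $\iota_{\zeta_\sigma}\Omega_0$, with $\zeta_\sigma\in\Theta_\sigma|_{X_\tau}$. Then
$$\pi_\rho|_S=[\iota_{q'_\rho}\Omega_0],\qquad q'=\pm q+\tfrac1k\delta\zeta .$$
Up to sign, $q'$ has the same displacements as $q$.

Let $v_\rho$ be the regular vector field on $V\cap X_\tau$ induced by $q'_\rho$. By (8), the form $\iota_{v_\rho}\mathrm{vol}_\tau$ is exact on $S$. Taking partial sums around $\tau$ gives regular fields $v_\sigma$ such that $v_\rho=v_{\sigma'}-v_\sigma$ and each $\iota_{v_\sigma}\mathrm{vol}_\tau$ is exact on $S$. Lift $v_\sigma$ to a field $\xi_\sigma\in\Theta_\sigma|_{X_\tau}$ that kills two chosen normal characters. Then $\iota_{\xi_\sigma}\Omega_0$ is exact. Replacing $q'$ by $q'-\delta\xi$, we may assume that all $v_\rho$ are zero.

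Now the polar part of $q'_\rho$ along $W$ is the term $c_\rho\partial_\rho$ of §3.3. Taking the residue of (8) along $W$, Lemma 1 gives
$$[\operatorname{Res}_W(c_\rho\,\mathrm{vol}_\tau)]\in C(W^\circ).$$
The same then holds for the differences $c_\rho-c_{\rho'}$. This completes the induction.

### Step 7. Extension across $Z$

Let $j:U\to X$ be the inclusion, and put $\mathcal O_{X_k}=j_*\mathcal O_{U_k}$. The sequence
$$0\to\mathcal O_X\xrightarrow{t^k}\mathcal O_{X_k}\to\mathcal O_{X_{k-1}}\to0$$
is exact on $U$ and on every $V(\rho)$. The complement of these sets has codimension at least three, and $X$ is Cohen–Macaulay. So the sequence is exact everywhere, and the $X_k$ form a flat formal scheme $\hat X$ over $\Bbbk[[t]]$.

The ideal of $D$ is maximal Cohen–Macaulay, and $D$ misses the orbits $T_\rho$. The same argument therefore extends the horizontal boundary to a flat deformation $\hat D$ of $D$.

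Off $Z$, compatible lifts of toric charts show that $(\hat X,X;\hat D)$ is locally the completion of a log smooth morphism. Finally, $\hat X$ is Cohen–Macaulay and normal off $Z$, so it is normal by Serre's criterion, as in [GS, Prop. 2.42]. This proves Theorem A. ∎

## 5. Proof of Proposition B

Part 1 is immediate. For $n=3$ we have $X_\tau=\mathbb P^1$, and $Z$ misses its two fixed points.

For part 2, let $E=Z_\rho\cap X_\tau$ have Laurent equation $f$, and put $S=T_\tau\setminus E$. By (i), the space $H^0(\mathcal O(E))\,\mathrm{vol}_\tau$ has the basis $z^m\mathrm{vol}_\tau/f$, indexed by the vertices $m$ of the Newton polytope. This space contains $L(S)$.

For each vertex, take the iterated residue at a corresponding fixed point of a toric resolution. Up to nonzero scalars, these functionals on $H^{n-2}(S)$ are dual to the basis above. They vanish on $C(S)$ by Lemma 1, so they are linearly independent on $L(S)$. Hence $L(S)=H^0(\mathcal O(E))\,\mathrm{vol}_\tau$. As $\mathcal O(E)$ is globally generated, the pair is log canonical.

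At points of $T_\tau$, (NC) follows from irreducibility. Every other special point is a generic point of $Z\cap X_\omega$ for some $\omega$ of codimension three. There (NC) can fail only if two distinct divisors on some $X_\tau$ share that component. In that case two faces of their Newton polytopes have a common nontrivial Minkowski summand, and so have parallel edges. ∎

## 6. Proof of Theorem C

We use the two Minkowski decompositions of the hexagon, into three segments and into two triangles. They give the two components of Altmann's versal deformation of the cone over the hexagon [Al]. We impose one decomposition on each side of a codimension one stratum.

### The affine manifold

Let $\Sigma$ be the complete fan in $\mathbb Z^2$ with rays $u_j$, $j\in\mathbb Z/6$, where $u_{j-1}+u_{j+1}=u_j$. Let $|u|$ be the piecewise linear function with $|u_j|=1$. All its kinks equal $1$.

Choose integral piecewise linear functions $\psi_i^+$ ($i=1,2,3$) with kink $1$ on the rays $j\equiv i\bmod3$. Choose $\psi_i^-$ ($i=1,2$) with kink $1$ on the rays $j\equiv i\bmod2$. All other kinks are zero. Adjust by linear functions so that $\sum\psi_i^+=\sum\psi_i^-=|u|$.

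With $I=[0,1]\times\{0\}\subset\mathbb R^2$, put
$$\Xi_1^\pm=\operatorname{conv}\big(I,(0,\pm1)\big),\qquad\Xi_2^\pm=\operatorname{conv}\big(I,(1,\pm1)\big),\qquad\Xi_3^+=I .$$
Fix a large integer $N$. For $|u|\le1$, define the polygons
$$\Gamma^+(u)=\sum_{i=1}^3\big(2N-\psi_i^+(u)\big)\Xi_i^+,\qquad\Gamma^-(u)=\sum_{i=1}^2\big(3N-\psi_i^-(u)\big)\Xi_i^- .$$
They meet in the edge $(6N-|u|)I$, which we call the *equator*. Their union is convex, since the edges adjacent to the equator are vertical.

Let $B$ be the union of the twelve lattice polytopes
$$\{(u,p):u\in\operatorname{conv}(0,u_j,u_{j+1}),\ p\in\Gamma^\pm(u)\}.$$
A vertex of $\Gamma^\pm(u)$ determines vertices $v_i\in\Xi_i^\pm$. At the corresponding vertices of $B$, use the chart
$$(u,p)\mapsto\Big(u,\ p+\sum_i\psi_i^\pm(u)v_i\Big).$$
The two formulas agree at the equator, where all the $v_i$ are equal. Each chart identifies a neighbourhood of the vertex with a product of two fans with convex support. Along any cell, two charts differ by vectors tangent to that cell. So $B$ is an integral tropical manifold in the sense of [GS, Def. 1.2].

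Let $\varphi$ have kink $2$ along the slabs $\rho_j^\pm$ over the rays $u_j$, and kink $1$ along the equatorial slabs. Take trivial open gluing data, and let $(X,D)$ be the resulting pair.

### The log structure

The affine open set at the origin of $B$ has coordinate ring $\Bbbk[\Sigma]\otimes\Bbbk[x,y,y']/(yy')$, where
$$\Bbbk[\Sigma]=\Bbbk[x_1,\dots,x_6]/(x_{j-1}x_{j+1},\ x_jx_{j+3}).$$
Give the equatorial slabs the function $1$. Give $\rho_j^\pm$ the restriction of
$$f_j=1+x+a_jy+b_jy',\qquad(a_1,a_2,a_3)=(1,x,0),\quad(b_1,b_2)=(1,x),$$
where $a_j$ has period $3$ and $b_j$ has period $2$. This restriction has Newton polygon $\Xi_i^\pm$, with $i\equiv j$ modulo $3$ or $2$ respectively.

By (1), passing to another vertex chart multiplies the slab function by $z^{-v_i}$. The result is regular with constant term $1$.

Condition (2) holds on the two strata $\tau^\pm$ over $u=0$, because $d_j+d_{j+3}=0$ and $d_j+d_{j+2}+d_{j+4}=0$. It holds along the equator, because both restrictions of $f_j$ equal $1+x$ there. So $X$ is a positive, pre-polarized toric log CY-pair.

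Conditions (i) and (ii) of local rigidity are clear. Condition (iii) has content only at $\tau^\pm$, since every other $\tau$ carries at most one polytope of positive dimension. It asks that functions on the vertices of the $\Xi_i$ be constant whenever their sum vanishes at every vertex of $\sum\Xi_i$. The two non-horizontal edges of each triangle have outer normals shared with no other edge. So the functions on the triangles are constant, and then so is the function on $\Xi_3^+$. Thus $X$ is locally rigid.

### The obstruction

Suppose $X$ arises from a formal toric degeneration. Let $A$ be its $t$-adically complete coordinate ring over the affine open set above. At the generic point of a slab, $X$ is a node times a smooth variety. The deformation of this node is trivial modulo $t^{l_\rho}$, and its class at the next order is the slab function.

Lift $x,y,y'$ to $A$. The equatorial slabs give $yy'=t(1+\alpha y+\beta y'+t\gamma)$. Replace $(y,y')$ by $(y-t\beta,\ y'-t\alpha)$ and rescale $y$ by a unit congruent to $1$ modulo $t$. This gives $yy'=t$. So $A$ is an algebra over the $t$-adic completion $R$ of $\Bbbk[x,y,y']$, and it is flat over $R$ modulo each power of $t$.

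By [AC, Thm. 4.6 and Prop. 4.7], the space $T^1(\Bbbk[\Sigma])$ has the following basis. For each $j$ and each $a\ge1$, send $x_{j-1}x_{j+1}$ to $x_j^a$ and all other generators of the ideal to zero.

The slabs $\rho_j^\pm$ have kink two, so the class of $A/t^2$ in $T^1\otimes R/t$ vanishes. Put $\varepsilon=t^2$. Then $A/\varepsilon=\Bbbk[\Sigma]\otimes R/\varepsilon$. Applying the description of $T^1$ to $A/\varepsilon^2$, we find lifts $x_j$ with
$$x_{j-1}x_{j+1}\equiv\varepsilon\,x_jF_j(x_j)\bmod\varepsilon^2,\qquad x_jx_{j+3}=\varepsilon^2h_j .$$
Here $F_j\in R[x_j]$ satisfies $F_j\equiv f_j\bmod t$, and $h_j=h_{j+3}\in A$.

Compute $x_{j-1}x_{j+1}x_{j+2}$ in two ways and divide by $\varepsilon^2$. This gives
$$h_{j-1}\,x_{j+1}\equiv F_j(x_j)F_{j+1}(x_{j+1})\,x_{j+1}\pmod{\varepsilon,\ x_{j+2}} .$$
Comparing coefficients of $x_{j+1}$ shows that the constant term of $h_{j-1}$ is $F_j(0)F_{j+1}(0)$ modulo $\varepsilon$. Since $h_0=h_3$,
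$$F_1(0)F_2(0)\equiv F_4(0)F_5(0)\pmod{t^2}.$$

Let $\mathfrak m=(1+x,y,y')\subset R$. All the $f_j$ lie in $\mathfrak m$, and so does $t$. Since $F_j(0)\in f_j+tR$, the congruence implies $f_1f_2-f_4f_5\in t\mathfrak m$. But
$$f_1f_2-f_4f_5=(a_1-a_2)(b_2-b_1)\,yy'=-(1-x)^2\,t,$$
and $(1-x)^2\equiv4\bmod\mathfrak m$. This contradiction proves Theorem C. ∎

**Remark.** At the point $x=-1$ of the equatorial curve over $u=0$, all twelve slabs $\rho_j^\pm$ form a single branch, which violates (NC). The step of [GS] that does not apply is in the proof of Proposition 3.23(2). There, regularity of a sum of fractions $z^m/f_\rho$ along a toric divisor is used to bound the exponents of the individual terms. This can fail when distinct denominators have a common zero on that divisor. In the example, $\sum_{j\text{ odd}}y^{-1}f_j^{-1}\partial_{\rho_j^+}$ is regular along $y=0$, although none of its terms is.
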